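# Schiffer operators on arbitrary domains and the capacity criterion for Sobolev extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schippers, Shirazi and Staubach proved that the Schiffer operator is an isomorphism for the complement of finitely many quasidisks in a compact Riemann surface. We determine all domains with nonempty exterior for which their theorem holds: they are exactly the quasiextremal distance domains. We also characterize surjectivity in $L^p$. Both results follow from a theorem valid in every dimension. For $1<p<\infty$, a domain in a closed manifold, or a bounded domain in $\mathbb R^n$, is a $W^{1,p}$-extension domain if and only if its condenser $p$-capacities are comparable to the ambient ones.

## 1. Results

A domain is a nonempty connected open set. For a domain $\Omega$ in a Riemannian manifold $M$ and disjoint compact sets $F_0,F_1\subset\Omega$, put
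$$\operatorname{cap}_p(F_0,F_1;\Omega)=\inf\int_\Omega|\nabla v|^p .$$
The infimum is over real locally Lipschitz $v$ with $v\le0$ on $F_0$ and $v\ge1$ on $F_1$. We say that $\Omega$ satisfies $(C_p)$ if there is $\Lambda<\infty$ such that, for all such pairs,
$$\operatorname{cap}_p(F_0,F_1;M)\le\Lambda\operatorname{cap}_p(F_0,F_1;\Omega).\tag{$C_p$}$$
If this holds with $p=\dim M$ for all pairs of disjoint *continua*, $\Omega$ is a *quasiextremal distance (QED) domain* [GM]. On a Riemann surface, this says that extremal distances in $\Omega$ and in $M$ are comparable.

### 1.1. The Schiffer operator

Let $R$ be a compact Riemann surface with a smooth conformal metric and Green's function $\mathcal G(w;z,q)$. Let $\Sigma\subset R$ be a domain with $\mathcal O=R\setminus\overline\Sigma\ne\emptyset$. The Schiffer operator acts on $(0,1)$-forms on $\mathcal O$ by
$$T\mu(z)=\frac1{\pi i}\iint_{\mathcal O}\partial_z\partial_w\mathcal G(w;z,q)\wedge_w\mu(w),\qquad z\in\Sigma .$$
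Write $A(G)$ for the $L^2$ holomorphic one-forms on $G$. Write $A^p(\Sigma)_e$ for the exact $L^p$ holomorphic one-forms on $\Sigma$, and $A(\Sigma)_e=A^2(\Sigma)_e$. Set
$$V^p=\Big\{\mu\in L^p_{0,1}(\mathcal O):\iint_{\mathcal O}\beta\wedge\mu=0\ \ \forall\beta\in A(R)\Big\},\qquad V=V^2\cap\overline{A(\mathcal O)},$$
where the last bar denotes complex conjugation.

For one Jordan curve on the sphere, $T:V\to A(\Sigma)_e$ is an isomorphism exactly when the curve is a quasicircle (Napalkov and Yulmukhametov [NY]). On compact surfaces, sufficiency was proved for one separating quasicircle in [SS1] and for finitely many quasidisks in [SSS]. The later scattering theory [SS2] treats more general finite systems of quasicircles.

The authors of [SSS] note that they generalize only one direction of [NY]. Their stated interest is in how the geometry of the surfaces is reflected in the operator. For invertibility, the following is a complete answer.

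**Theorem A.** *For every such $R$ and $\Sigma$, the following are equivalent.*

1. *$T:V\to A(\Sigma)_e$ is an isomorphism.*
2. *$T:V\to A(\Sigma)_e$ is onto.*
3. *$\Sigma$ is a QED domain.*

*Moreover, for each $1<p<\infty$, $T:V^p\to A^p(\Sigma)_e$ is onto if and only if $\Sigma$ satisfies $(C_p)$.*

Nothing is assumed about $\partial\Sigma$, which may have uncountably many components. Section 7 deduces the converse of the main theorem of [SSS] and an approximation theorem in arbitrary connectivity.

### 1.2. Sobolev extension

Write $|x-y|$ for Riemannian distance, $|F|$ for volume, and $\Omega(x,r)=\Omega\cap B(x,r)$.

**Theorem B.** *Let $\Omega$ be a domain in a closed connected Riemannian manifold $M$ of dimension $n\ge2$, and let $1<p<\infty$. The following are equivalent.*

**(a)** *Every $u\in W^{1,p}(\Omega)$ is the restriction of a function in $W^{1,p}(M)$.*

**(b)** *$\Omega$ satisfies $(C_p)$.*

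**(c)** *There are $c,C>0$ such that*
$$|\Omega(x,r)|\ge cr^n\qquad(x\in\overline\Omega,\ 0<r\le1)\tag{D}$$
*and, for all disjoint compact $F_0,F_1\subset\Omega$,*
$$\int_{F_0}\int_{F_1}\frac{dx\,dy}{|x-y|^{n+p}}\le C\operatorname{cap}_p(F_0,F_1;\Omega).\tag{K}$$

*For $p=n$ these are also equivalent to* **(d)** *$\Omega$ is a QED domain.*

*When the conditions hold, there is $\varepsilon>0$ such that one explicit linear extension operator is bounded from $W^{1,t}(\Omega)$ to $W^{1,t}(M)$ for all $t\in[p,p+\varepsilon]$.*

The theorem also holds for bounded domains in $M=\mathbb R^n$. To see this, place a ball $B\supset\overline\Omega$ in a large flat torus. A cutoff shows that the two extension properties agree. By reflection across $\partial B$, both ambient capacities are comparable to capacity in $B$.

**Previous results.**

- The necessity of $(C_p)$ is classical; see Gehring and Martio [GM] and Koskela [K1]. The analogue of (a)⇔(b) for $BV$, with perimeter in place of capacity, is due to Burago and Maz'ya [BM].
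- Uniform domains are extension domains (Jones [J]). Bounded simply connected planar extension domains are characterized in [VGL] for $p=2$, in [S2] for $p>2$, and in [KRZ] for $1<p<2$.
- For general domains, Hajłasz, Koskela and Tuominen [HKT] proved that (a) is equivalent to (D) together with equality of $W^{1,p}(\Omega)$ and the Hajłasz–Sobolev space.
- Condition (D) and a $p$-Poincaré inequality on the balls of $\Omega$ imply (a), by way of the Keith–Zhong theorem [KZ]; see [GIZ]. For $p\ge n$, extension passes to larger exponents [K2].

**What is new.** The main new assertions are Theorem A and, for $1<p<n$, the sufficiency of $(C_p)$ and the improvement of the exponent. For $p\ge n$, the equivalence (a)⇔(b) can also be reached by combining [HK] with the Poincaré inequality results above.

That route is unavailable for $p<n$, because extension domains need not satisfy a Poincaré inequality on balls. The standard example is a planar domain that agrees near a point with two opposite quadrants. The attributions and novelty claims here rest on my recollection of the literature.

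**Method.** Capacity controls one slab $\{a<u<b\}$ at a time, and summing over all slab widths diverges. We first show that the divergence affects only the gradient term of a local inequality (§3). An absorption argument then gives an extension estimate for $t>p$ with constant $O((t-p)^{-1/p})$ (§§4–5). Finally, interpolation shows that failure at $p$ would force growth at least of order $(t-p)^{-1}$ (§6).

## 2. Preliminaries and the necessary conditions

Scale $M$ to have diameter $1$. Functions may be complex valued. Constants may depend on $M,\Omega,p$, but not on functions, points or radii. We use the Sobolev, Morrey, Rellich and Meyers–Serrin theorems, and the following standard facts.

**(F1)** We have $|B(x,r)|\le Cr^n$, with the reverse bound for $r\le1$. Hence $\int_M(|x-y|+s)^{-n-p}dy\le Cs^{-p}$.

**(F2)** On balls $B\subset M$ of radius $r$, $\inf_c\int_B|U-c|^q\le Cr^q\int_B|\nabla U|^q$ for $q=1,p$.

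**(F3)** The maximal function $\mathcal Mf(x)=\sup_{r>0}r^{-n}\int_{B(x,r)}|f|$ satisfies $\|\mathcal Mf\|_q\le C\frac q{q-1}\|f\|_q$ for $q>1$. For Lipschitz $U$,
$$|U(x)-U(y)|\le C|x-y|\big(\mathcal M|\nabla U|(x)+\mathcal M|\nabla U|(y)\big).$$

**(F4)** $M$ has the Loewner property [HK]: for disjoint nondegenerate continua, $\operatorname{cap}_n(F_0,F_1;M)$ is bounded below by a positive decreasing function of $\operatorname{dist}(F_0,F_1)/\min_i\operatorname{diam}F_i$. In any domain, capacity equals the modulus of the family of connecting curves [KS].

**(F5)** The operator $\mathcal J=(1-\Delta)^{-1/2}$ is an isomorphism $L^q(M)\to W^{1,q}(M)$. The bounds for it and its inverse are locally uniform in $q\in(1,\infty)$.

**Lemma 1.** *Assume (a). Every $u\in W^{1,p}_{\rm loc}(\Omega)$ with $\nabla u\in L^p(\Omega)$ has an extension $U\in W^{1,p}(M)$ with $\|\nabla U\|_p\le C\|\nabla u\|_{L^p(\Omega)}$. Moreover, (b) holds.*

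*Proof.* By the open mapping and Rellich theorems, $W^{1,p}(\Omega)$ embeds compactly in $L^p(\Omega)$. Since $\Omega$ is connected, it follows that $\|u-u_B\|_{L^p(\Omega)}\le C\|\nabla u\|_{L^p(\Omega)}$, where $u_B$ is the mean over a fixed ball $B\Subset\Omega$. Truncation extends this inequality to all $u$ in the statement. Now extend $u-u_B$ and add back the constant.

Let $v$ be admissible for $(F_0,F_1;\Omega)$, with finite energy. The function $\min\{1,(3v-1)_+\}$ is $0$ near $F_0$ and $1$ near $F_1$. Its extension can therefore be approximated in $W^{1,p}(M)$ by smooth admissible functions. This gives (b). ∎

**Lemma 2.** *Condition (b) implies (c). For $p=n$, condition (d) implies (D).*

*Proof.* The density argument is of a standard type; compare [GM, HKT]. It suffices to treat $x\in\Omega$ and $r\le r_*$, where all balls of radius $r_*$ have volume at most $|\Omega|/2$. Put $m(r)=|\Omega(x,r)|$.

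Suppose $p\ge n$. A path in $\Omega$ from $x$ to the complement of $B(x,r)$ contains continua
$$F_1\subset\overline B(x,r/4),\qquad F_0\subset\overline B(x,r)\setminus B(x,r/2)$$
of diameter at least $r/4$. Their capacity in $M$ is at least $cr^{n-p}$, by (F4) if $p=n$ and by Morrey's inequality if $p>n$. A radial test function bounds their capacity in $\Omega$ by $Cr^{-p}m(r)$. This proves (D) using only continua.

Suppose $p<n$. The Sobolev–Poincaré inequality gives
$$\min(|F_0|,|F_1|)^{1-p/n}\le C\operatorname{cap}_p(F_0,F_1;M).$$
Exhaust $\Omega(x,r/2)$ and $\Omega\setminus B(x,r)$ by compact sets. Then (b) and a radial test function give $m(r/2)^{1-p/n}\le Cr^{-p}m(r)$. Thus $a(r)=r^{-n}m(r)$ satisfies
$$a(r/2)\le Ca(r)^{n/(n-p)}.$$
If $a(r)$ were below a fixed small constant, iteration would give $a(2^{-k}r)\to0$. This is impossible at an interior point, so (D) holds.

For (K) we use an argument from [Ng]. Let $U$ be admissible on $M$. By (F3), with $h=C\mathcal M|\nabla U|$, every $(x,y)\in F_0\times F_1$ satisfies $|x-y|\ge1/h(x)$ or $|x-y|\ge1/h(y)$. By (F1), the double integral in (K) is at most $C\int h^p\le C\int|\nabla U|^p$. Take the infimum over $U$ and apply (b). ∎

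By the Lebesgue density theorem, (D) implies $|\partial\Omega|=0$.

## 3. A logarithmic inequality

**Lemma 3.** *Assume (K). Let $u\in W^{1,p}(\Omega)$ be locally Lipschitz. Let $x_0\in M$, $r>0$, $L\ge2$, and put $D=\Omega(x_0,r)$ and $D'=\Omega(x_0,2r)$. Then*
$$\int_D\int_D\frac{|u(x)-u(y)|^p}{(|x-y|+r/L)^{n+p}}\,dx\,dy\le \frac C{r^p}\inf_c\int_{D'}|u-c|^p+C\log L\int_{D'}|\nabla u|^p,$$
*with $C$ independent of $L$.*

The essential point is that the first term on the right carries no factor $\log L$.

*Proof.* It suffices to prove the bound with $c=0$. Splitting into real and imaginary parts, and then into positive and negative parts, we may assume $u\ge0$. By symmetry, consider only pairs with $d=u(y)-u(x)>0$.

By (F1), the pairs with $d\le u(y)/L$ contribute at most
$$CL^{-p}(r/L)^{-p}\int_Du^p=Cr^{-p}\int_Du^p .$$

For any other pair, choose $h\in2^{\mathbb Z}$ with $d/4<h\le d/2$, and put $m=\lfloor u(x)/h\rfloor+1$. Then
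$$u(x)\le mh,\qquad u(y)\ge(m+1)h,\qquad1\le m\le4L .$$
These pairs therefore contribute at most $\sum_h\sum_{1\le m\le4L}(4h)^pI_{h,m}$, where
$$I_{h,m}=\int_{D\cap\{u\le mh\}}\int_{D\cap\{u\ge(m+1)h\}}|x-y|^{-n-p}\,dy\,dx.$$

Take a $1/r$-Lipschitz cutoff $0\le\phi\le1$ equal to $1$ on $B(x_0,r)$ and to $0$ off $B(x_0,2r)$. The function $\phi\min\{1,(u-mh)_+/h\}$ is admissible for all compact subsets of the two sets in $I_{h,m}$. Hence (K) gives
$$h^pI_{h,m}\le C\int_{D'\cap\{mh<u<(m+1)h\}}|\nabla u|^p+Cr^{-p}h^p\,|D'\cap\{u>mh\}| .$$

We sum over $h$ and $m$. For each $h$, a number $\tau>0$ lies in at most one of the intervals $(mh,(m+1)h)$, and it can do so only if $h<\tau<(4L+1)h$. So the gradient terms overlap at most $C\log L$ times. For the other terms, since $p>1$,
$$\sum_h\sum_{m\ge1}h^p\mathbf 1_{\{mh<\tau\}}\le\tau\sum_{h<\tau}h^{p-1}\le C\tau^p .$$
Put $\tau=u(x)$ and integrate over $D'$. ∎

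## 4. The extension operator

In this section we assume only (D). We use a version of the Whitney averaging operator of [S1, HKT]. Put $\delta(x)=\operatorname{dist}(x,\Omega)$. For $0\le s\le1$ let
$$\rho=\rho_s(x)=\max\{s,8\delta(x)\},\qquad k_s(x,y)=(\rho_s(x)-2|x-y|)_+ .$$
Where $\rho>0$, define
$$E_su(x)=\frac{\int_\Omega k_s(x,y)u(y)\,dy}{\int_\Omega k_s(x,y)\,dy}.$$

If $x^*\in\overline\Omega$ is nearest to $x$, then $k_s(x,\cdot)\ge\rho/2$ on $\Omega(x^*,\rho/8)$. So the denominator is at least $c\rho^{n+1}$. The kernel is bounded by $\rho$, is $10$-Lipschitz in $x$, and vanishes for $|x-y|\ge\rho/2$. Also, $E_s$ preserves constants. The quotient rule shows that $E_su$ is locally Lipschitz on $\{\rho>0\}$, with
$$|E_su|\le C\mathcal M(u\mathbf 1_\Omega),\qquad|\nabla E_su(x)|\le C\rho^{-n-1}\inf_c\int_{\Omega(x,\rho)}|u-c| .\tag{1}$$
For $s>0$, $E_su$ is Lipschitz on $M$. For continuous $u\in L^p(\Omega)$, dominated convergence gives $E_su\to u$ in $L^p(\Omega)$ as $s\to0$.

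Define, almost everywhere on $M$,
$$Eu=\begin{cases}u&\text{on }\Omega,\\E_0u&\text{on }M\setminus\overline\Omega,\end{cases}\qquad PU=E(U|_\Omega).$$
By (1), $E:L^q(\Omega)\to L^q(M)$ is bounded for $1<q<\infty$. Clearly $P^2=P$.

**Lemma 4.** *If $U$ is Lipschitz, then $PU$ has a Lipschitz representative equal to $U$ on $\overline\Omega$. The operator $P$ is bounded on $W^{1,q}(M)$, locally uniformly in $q\in(1,\infty)$.*

*Proof.* By (1), the functions $E_s(U|_\Omega)$, $s>0$, are uniformly Lipschitz. As $s\to0$, they converge to $U$ on $\overline\Omega$ and to $E_0(U|_\Omega)$ elsewhere. This proves the first claim.

On $\Omega$ we have $\nabla PU=\nabla U$. Off $\overline\Omega$, (1) and (F2) give $|\nabla PU|\le C\mathcal M|\nabla U|$. Since $|\partial\Omega|=0$, the second claim follows from (F3) and the density of Lipschitz functions. ∎

## 5. The main estimate

**Proposition 5.** *Assume (c). There are $\varepsilon,C>0$ such that, for every smooth $u\in W^{1,p}(\Omega)$ and with $f=(|u|^p+|\nabla u|^p)\mathbf 1_\Omega$,*
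$$\int_{M\setminus\overline\Omega}|\nabla E_0u|^t\le C\int_M(\mathcal Mf)^{t/p}\qquad(p\le t\le p+\varepsilon),\tag{I}$$
$$\liminf_{s\to0}\|\nabla E_su\|_{L^p(\Omega)}\le C\|u\|_{W^{1,p}(\Omega)} .\tag{II}$$

*Proof.* Put $r_j=16^{-j}$. For $x\in M$ and $y\in\Omega$ define
$$g(x,r)^p=r^{-n-p}\inf_c\int_{\Omega(x,r)}|u-c|^p,\qquad g_j(x)=g(x,r_j),$$
$$\gamma_j(y)^p=r_j^{-n-p}\int_{\Omega(y,r_j)}|u(z)-u(y)|^pdz,\qquad H_j(x)^p=\sup_{r\ge r_j}r^{-n}\int_{B(x,r)}f .$$
Each $g_j$ is bounded. We have $g_j\le\gamma_j$ on $\Omega$, $g_j\le r_j^{-1}H_j$, and $H_j\le H_{j+1}$. Also,
$$g(x,r)\le(r'/r)^{1+n/p}g(x',r')\quad\text{if }B(x,r)\subset B(x',r').\tag{2}$$
By (1) and Hölder's inequality,
$$|\nabla E_su(x)|\le Cg(x,\rho_s(x)).\tag{3}$$

Let $N$ be a positive integer, to be fixed in Step 5. **Until then, only constants written $C_N$ depend on $N$.**

**Step 1: $N$ scales at once.** For $j\ge0$,
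$$\sum_{i=1}^Nr_{j+i}^{-n-p}\mathbf 1_{\{|y-z|<r_{j+i}\}}\le C(|y-z|+r_{j+N})^{-n-p}.$$
Lemma 3, with $r=3r_j$ and $L=3\cdot16^N$, therefore gives
$$\sum_{i=1}^Nr_j^{-n}\int_{\Omega(x,2r_j)}\gamma_{j+i}^p\le Cg_{j-1}(x)^p+CNH_j(x)^p .\tag{4}$$
For $j=0$ this yields $N^{-1}\sum_{i=1}^N\int_\Omega\gamma_i^p\le C\int f$ for every $N$. By (3), $|\nabla E_{r_i}u|\le C\gamma_i$ on $\Omega$. This proves (II).

**Step 2: raising the exponent.** Put $\Gamma=16^{(N+1)(1+n/p)}$, and choose $\varepsilon=\varepsilon(N)\in(0,1]$ with $\Gamma^\varepsilon\le2$. From now on $p\le t\le p+\varepsilon$.

By (2), $g_{j+i}(y)\le\Gamma g_{j-1}(x)$ for $y\in\Omega(x,r_j)$ and $1\le i\le N$. Hence $g_{j+i}(y)^t\le2g_{j-1}(x)^{t-p}\gamma_{j+i}(y)^p$. Using (4) and the inequality $a^{t-p}b^p\le a^t+b^t$ with $b=N^{1/p}H_j(x)$, we obtain
$$\sum_{i=1}^Nr_j^{-n}\int_{\Omega(x,r_j)}g_{j+i}^t\le Cg_{j-1}(x)^t+C_NH_j(x)^t .\tag{5}$$

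**Step 3: contraction away from holes.** For $j\ge1$ let
$$Y_j=\Big\{x\in\Omega:\sup_{B(x,r_j)}\delta>r_{j+N+1}\Big\}.$$
These are the points near which the complement of $\Omega$ has a hole of size comparable to $r_j$.

Suppose $x\in\Omega\setminus Y_j$. Fix $1\le i\le N$ and put $s=r_{j+i}/2$. On $B(x,r_j)$ we have $\delta\le s/8$, and so $\rho_s=s$. For $y\in B(x,r_j)$, condition (D) gives $|\Omega(y,s)|\ge cs^n$. Also $g(y,s)\le C\gamma_{j+i}(z)$ for every $z\in\Omega(y,s)$. Averaging over $z$, and using (3) and Fubini's theorem, gives
$$\int_{B(x,r_j)}|\nabla E_su|^p\le C\int_{\Omega(x,2r_j)}\gamma_{j+i}^p .$$
On $\Omega$, the definition of $E_s$ gives $|u-E_su|\le Cs\gamma_{j+i}$. Apply (F2) to $E_su$ on the *whole* ball $B(x,r_j)$. Together with the last two estimates, this yields
$$g_j(x)^p\le Cr_j^{-n}\int_{\Omega(x,2r_j)}\gamma_{j+i}^p .$$
Averaging over $i$ and using (4), we find
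$$g_j(x)^p\le\frac CNg_{j-1}(x)^p+CH_j(x)^p .$$

For all sufficiently large $N$, it follows that $g_j\le\max\{\frac12g_{j-1},CH_j\}$ on $\Omega\setminus Y_j$. Thus, throughout $\Omega$,
$$g_j^t\le\mathbf 1_{Y_j}g_j^t+\tfrac12g_{j-1}^t+CH_j^t .$$
Since $g_0\le H_0$ and $H_j$ increases with $j$, iteration gives
$$g_j^t\le\sum_{i=1}^j2^{i-j}\mathbf 1_{Y_i}g_i^t+CH_j^t\quad\text{on }\Omega,\qquad j\ge0 .\tag{6}$$

**Step 4: packing the holes.** Put $\eta=16^{-2N-1}$ and
$$Z_j=\Big\{x\in\Omega:\sup_{B(x,2r_j)}\delta>\eta r_j\Big\}\supset Y_j,\qquad Q=\sum_{j\ge1}\int_{Z_j}H_j^t .$$
We claim that
$$Q\le C_N\int_M(\mathcal Mf)^{t/p}.\tag{7}$$
Let $W_j=\{\eta r_j/2<\delta<3r_j\}$. If $x\in Z_j$, then $W_j\cap B(x,3r_j)$ contains a ball of radius $\eta r_j/2$. Moreover, $H_j(x)^p\le4^n\mathcal Mf(z)$ for every $z\in B(x,3r_j)$. Hence
$$H_j(x)^t\le C_Nr_j^{-n}\int_{W_j\cap B(x,3r_j)}(\mathcal Mf)^{t/p}.$$
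Integrating in $x$ gives $\int_{Z_j}H_j^t\le C_N\int_{W_j}(\mathcal Mf)^{t/p}$. The sets $W_j$ overlap at most $C_N$ times, which proves (7).

**Step 5: absorption.** Put $a_j=\int_{Y_j}g_j^t$ and $\sigma_J=\sum_{j=1}^Ja_j<\infty$.

If $y\in Y_{j+i}$ with $1\le i\le N$, then $\Omega(y,r_j)\subset Z_j$. By (D) and Fubini's theorem,
$$a_{j+i}\le C\int_{Z_j}r_j^{-n}\int_{\Omega(x,r_j)}g_{j+i}(y)^t\,dy\,dx .$$
Thus (5) gives
$$\sum_{i=1}^Na_{j+i}\le C_*\int_{Z_j}g_{j-1}^t+C_N\int_{Z_j}H_j^t,\tag{8}$$
where $C_*$ is independent of $N$.

Sum (8) over $1\le j\le J$. On the left, each $a_m$ with $N<m\le J$ occurs $N$ times. For $m\le N$ we have $a_m\le C_NQ$, because $g_m\le r_m^{-1}H_m$. On the right, (6) gives
$$\sum_{j=1}^J\int_{Z_j}g_{j-1}^t\le2\sigma_J+CQ .$$
Consequently
$$N\sigma_J\le2C_*\sigma_J+C_NQ .$$
Now fix $N\ge4C_*$, large enough for Step 3. This also fixes $\varepsilon$. Absorb the first term, let $J\to\infty$, and use (7):
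$$\sum_{j\ge1}a_j\le C\int_M(\mathcal Mf)^{t/p}.\tag{9}$$

**Step 6: proof of (I).** Suppose $r_{j+2}<\delta(z)\le r_{j+1}$ with $j\ge1$. The set $\Omega(z,r_j/2)$ has volume at least $cr_j^n$ and is contained in $Y_j$. For each $x$ in this set, (2) gives $g(z,8\delta(z))\le Cg_j(x)$. By (3),
$$|\nabla E_0u(z)|^t\le Cr_j^{-n}\int_{Y_j\cap B(z,r_j)}g_j^t .$$
The integral of the left side over all such $z$ is therefore at most $Ca_j$. Where $\delta(z)>r_2$, (3) directly gives $|\nabla E_0u(z)|^p\le C\mathcal Mf(z)$. Now (9) proves (I). ∎

## 6. Reaching the exponent $p$

At $t=p$, estimate (I) is insufficient, because $\mathcal M$ is unbounded on $L^1$. We use the following form of Shneiberg's stability lemma [Sh], and include its proof.

**Lemma 6.** *Let a linear operator $S:L^q(M)\to L^q(M;\mathbb C^m)$ be bounded, locally uniformly in $q\in(1,\infty)$. Then*
$$\kappa(q)=\inf_{\|\varphi\|_q=1}\|S\varphi\|_q$$
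*is locally Lipschitz on $(1,\infty)$.*

*Proof.* Fix $0<a<b<1$, and let $C_0$ bound $S$ for $1/q\in[a,b]$. Let $\theta_0,\theta_1\in[a+\eta,b-\eta]$, where $\eta>0$. For a scalar or vector function $\psi$ with $\|\psi\|_{1/\theta_0}=\nu$, set
$$\psi_z=\psi\,(|\psi|/\nu)^{z/\theta_0-1},$$
with value $0$ where $\psi=0$. Then $\psi_{\theta_0}=\psi$ and $\|\psi_z\|_{1/\operatorname{Re}z}=\nu$.

Let $\varphi$ be simple, with $\|\varphi\|_{1/\theta_0}=1$. The $L^1$-valued function
$$\Psi(z)=\frac{S(\varphi_z)-(S\varphi)_z}{z-\theta_0}$$
is analytic and bounded on the strip $a\le\operatorname{Re}z\le b$, since the numerator vanishes at $\theta_0$. On the two boundary lines, $\|\Psi(z)\|_{1/\operatorname{Re}z}\le2C_0/\eta$. Pairing with analytic families of simple functions and applying the three lines theorem, as in the Riesz–Thorin proof, gives the same bound at $\theta_1$. Hence
$$\kappa(1/\theta_1)\le\|S(\varphi_{\theta_1})\|_{1/\theta_1}\le\|S\varphi\|_{1/\theta_0}+\frac{2C_0}\eta|\theta_1-\theta_0| .$$
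Take the infimum over $\varphi$, and then exchange $\theta_0$ and $\theta_1$. ∎

**Proposition 7.** *If (D), (I) and (II) hold, then $E:W^{1,t}(\Omega)\to W^{1,t}(M)$ is bounded for $p\le t\le p+\varepsilon$.*

*Proof.* Let $p<t\le p+\varepsilon$. By (F3),
$$\|(\mathcal Mf)^{1/p}\|_t=\|\mathcal Mf\|_{t/p}^{1/p}\le C(t-p)^{-1/p}\|u\|_{W^{1,t}(\Omega)} .$$
Thus (I) and Lemma 4 give
$$\|PU\|_{W^{1,t}(M)}\le C(t-p)^{-1/p}\|U\|_{W^{1,t}(\Omega)},\tag{10}$$
first for smooth $U$ and then for all $U\in W^{1,t}(M)$. Here $C$ is independent of $t$.

Using a measurable orthonormal frame, regard
$$\Phi U=\big(\mathbf 1_\Omega U,\ \mathbf 1_\Omega\nabla U,\ U-PU,\ \nabla(U-PU)\big)$$
as a function with values in $\mathbb C^{2n+2}$. By Lemma 4 and (F5), $S=\Phi\mathcal J$ satisfies the hypothesis of Lemma 6. Writing $U=PU+(U-PU)$ and using (10), we get $\kappa(t)\ge c(t-p)^{1/p}$. Lemma 6 now gives
$$\kappa(p)\ge c(t-p)^{1/p}-C(t-p).$$
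Since $p>1$, the right side is positive for $t$ close to $p$. Therefore $\|U\|_{W^{1,p}(M)}\le C\|\Phi U\|_p$. Apply this to $PU$ and use $P^2=P$:
$$\|PU\|_{W^{1,p}(M)}\le C\|U\|_{W^{1,p}(\Omega)}\qquad(U\in W^{1,p}(M)).\tag{11}$$

It remains to treat functions not yet known to extend. Let $u\in W^{1,p}(\Omega)$ be smooth. Choose $s_k\to0$ realizing the lower limit in (II), and put $U_k=E_{s_k}u$. These functions are Lipschitz on $M$ and converge to $u$ in $L^p(\Omega)$. Thus $PU_k\to Eu$ in $L^p(M)$. By (11) and (II),
$$\limsup_k\|PU_k\|_{W^{1,p}(M)}\le C\|u\|_{W^{1,p}(\Omega)} .$$
Weak compactness gives $Eu\in W^{1,p}(M)$ with the same bound. The Meyers–Serrin theorem extends this to all $u\in W^{1,p}(\Omega)$.

Finally, let $p<t\le p+\varepsilon$ and let $u\in W^{1,t}(\Omega)$ be smooth. We now know that $Eu\in W^{1,p}(M)$. Since $|\partial\Omega|=0$, estimate (I) bounds its gradient in $L^t(M)$ by a multiple of $\|u\|_{W^{1,t}(\Omega)}$. Density finishes the proof. ∎

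**Proof of Theorem B.** Lemmas 1 and 2 give (a)⇒(b)⇒(c). Propositions 5 and 7 give (c)⇒(a) and the final assertion.

Let $p=n$. Clearly (b) implies (d). Assume (d). By Lemma 2 and (F4), $\Omega$ with the restricted distance and volume is a locally compact, Ahlfors $n$-regular Loewner space. Heinonen and Koskela [HK, Theorem 5.12] proved that every such space supports a weak $(1,n)$-Poincaré inequality. In our setting this gives $\lambda\ge1$ such that
$$r^{-n-1}\inf_c\int_{\Omega(x,r)}|u-c|\le C\Big(r^{-n}\int_{\Omega(x,\lambda r)}|\nabla u|^n\Big)^{1/n}$$
for $x\in\Omega$ and smooth $u\in W^{1,n}(\Omega)$. Unbounded $u$ are handled by truncation.

Recentring the ball in (1) at a point of $\Omega$, we obtain
$$|\nabla E_su(x)|^n\le C\rho^{-n}\int_{B(x,3\lambda\rho)}f .$$
With $s=0$ this gives (I). On $\Omega$ we have $\rho=s$, so Fubini's theorem gives (II). Proposition 7 now yields (a). ∎

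## 7. Schiffer operators

We use the standard $L^p$ solvability theorem for $\bar\partial$, where $1<p<\infty$. A form $\mu\in L^p_{0,1}(R)$ equals $\bar\partial U$ for some $U\in W^{1,p}(R)$ if and only if $\iint_R\beta\wedge\mu=0$ for all $\beta\in A(R)$. In that case $\|dU\|_p\le C\|\mu\|_p$.

Extend $\mu\in V^p$ by zero, and let $U$ be such a solution. It is holomorphic on $\Sigma$. The form $\partial_w\mathcal G$ is meromorphic in $w$, with simple poles of residues $-\frac12$ at $z$ and $\frac12$ at $q$. For $z,q\in\Sigma$, Stokes' theorem gives
$$\frac1{\pi i}\iint_R\partial_w\mathcal G\wedge\bar\partial U=U(q)-U(z).$$
Differentiating in $z$, we obtain
$$T\mu=-dU|_\Sigma .\tag{12}$$
In particular, $T:V^p\to A^p(\Sigma)_e$ is bounded for every $\Sigma$.

### Proof of Theorem A

*Sufficiency of $(C_p)$.* Let $dh\in A^p(\Sigma)_e$. By Theorem B and Lemma 1, $h$ extends to some $U\in W^{1,p}(R)$. Since $|\partial\Sigma|=0$, the form $\bar\partial U$ vanishes almost everywhere off $\mathcal O$. Hence it lies in $V^p$, and (12) gives $T(-\bar\partial U)=dh$.

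*Necessity of $(C_p)$.* Suppose $T:V^p\to A^p(\Sigma)_e$ is onto, and let $u\in W^{1,p}(\Sigma)$. Since $\mathcal O$ is open and nonempty, the pairing $\iint_{\mathcal O}\beta\wedge\overline{\beta_0}$ is nondegenerate on $A(R)$. We can therefore choose $\beta_0\in A(R)$ so that
$$\mathbf 1_\Sigma\bar\partial u+\mathbf 1_{\mathcal O}\overline{\beta_0}$$
annihilates $A(R)$. Write this form as $\bar\partial v$ with $v\in W^{1,p}(R)$.

By Weyl's lemma, $u-v$ is holomorphic on $\Sigma$, so $d(u-v)\in A^p(\Sigma)_e$. Surjectivity and (12) give $U\in W^{1,p}(R)$ with $d(u-v)=dU$ on $\Sigma$. As $\Sigma$ is connected, $v+U$ plus a constant extends $u$. Theorem B gives $(C_p)$.

*The case $p=2$.* Let $\mathcal N$ be the $L^2$ closure of $\bar\partial C_c^\infty(\mathcal O)$. Weyl's lemma gives
$$L^2_{0,1}(\mathcal O)=\overline{A(\mathcal O)}\oplus\mathcal N .$$
By Stokes' theorem and (12), $\mathcal N\subset V^2$ and $T\mathcal N=0$. Hence $V^2=V\oplus\mathcal N$ and $T(V)=T(V^2)$. The preceding paragraphs and Theorem B show that assertions 2 and 3 are equivalent.

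It remains to show that they imply injectivity on $V$. Suppose $\mu\in V$ and $T\mu=0$. By (12), $\mu=\bar\partial U$ with $U=0$ on $\Sigma$. Thus $PU=0$, where $P$ is the projection of §4 for $\Omega=\Sigma$.

Choose Lipschitz $U_k\to U$ in $W^{1,2}(R)$. By Lemma 4, the functions $U_k-PU_k$ are Lipschitz and vanish on $\overline\Sigma$, so they belong to $W_0^{1,2}(\mathcal O)$. They converge to $U$ in $W^{1,2}(R)$. Hence $\mu\in\mathcal N\cap V=\{0\}$. ∎

### Consequences

**Corollary 8 (converse of the theorem of [SSS]).** *Let $\Sigma$ be the complement in $R$ of finitely many pairwise disjoint closed topological disks. Then $T:V\to A(\Sigma)_e$ is an isomorphism if and only if every boundary curve is a quasicircle.*

*Proof.* Sufficiency is [SSS, Theorem 1.1]. Suppose $T$ is an isomorphism, so that $\Sigma$ is a $W^{1,2}$-extension domain. Let $K$ be one of the disks. Choose a conformal chart $\phi:D\to\mathbb C$ on a disk neighbourhood of $K$ that misses the other disks. Put $G=\widehat{\mathbb C}\setminus\phi(K)$, and take $\chi\in C_c^\infty(\phi(D))$ equal to $1$ near $\phi(K)$.

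For $u\in W^{1,2}(G)$, the function $(\chi u)\circ\phi$, continued by zero, lies in $W^{1,2}(\Sigma)$. Any extension $U$ of it is compactly supported in $D$. Then $U\circ\phi^{-1}+(1-\chi)u$ extends $u$ to the sphere. By Lemma 1, $G$ is a QED domain. A Jordan QED domain in the sphere is a quasidisk [GM]. ∎

**Corollary 9 (approximation in arbitrary connectivity).** *Let $\Sigma$ be a QED domain with $\mathcal O\neq\emptyset$. Let $\Sigma'\supset\Sigma$ be open, and suppose every component of $\mathcal O$ meets $Z=R\setminus\overline{\Sigma'}$. Then the holomorphic Dirichlet space of $\Sigma'$ restricts to a dense subspace of that of $\Sigma$.*

*Proof.* Let $X$ consist of the elements of $V^2$ that vanish off $Z$. Suppose $\mu\in V^2$ is orthogonal to $X+\mathcal N$. Orthogonality to $\mathcal N$ gives $\mu\in V$. Orthogonality to $X$ gives $\mu=\overline\beta$ on $Z$ for some $\beta\in A(R)$. By the identity theorem, $\mu=\overline\beta$ on all of $\mathcal O$. The definition of $V$ then forces $\mu=0$.

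So $X+\mathcal N$ is dense in $V^2$, and by Theorem A, $T(X)$ is dense in $A(\Sigma)_e$. By (12), each element of $T(X)$ is the differential of a holomorphic Dirichlet function on $\Sigma'$. ∎

**Example.** In infinite connectivity, the shapes of the individual boundary curves do not decide invertibility. In each annulus $\{2^{-k-1}<|z|<2^{-k}\}$, choose finitely many disjoint closed round disks covering a proportion of its area that tends to $1$ as $k\to\infty$. Remove these disks and the origin from the sphere. Every boundary curve of the resulting domain is a circle, but (D) fails at the origin. By Theorems A and B, its Schiffer operator is not onto.
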